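\documentclass[10pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{microtype}
\usepackage{enumitem}
\usepackage[margin=0.95in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\LL}{\mathbb L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\sM}{\mathsf M}
\newcommand{\eu}{\operatorname{eu}}
\newcommand{\Hom}{\operatorname{Hom}}

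\title[Cluster categorification of quiver Coulomb branches]
{Cluster Categorification of Quiver Coulomb Branches\\
and the Exact Range of Integral Generation\\
for Star-Shaped Quivers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every quiver without loops and every dimension vector, we identify the
Grothendieck ring of the Koszul-perverse heart with an upper quantum cluster
algebra over $\Z[v^{\pm1}]$. All cluster monomials are classes of simple
objects, and all exchange relations come from exact sequences. For a tree,
the cluster variables generate this ring once finitely many explicit elements
$1-v^{2j}$ are inverted. In particular this holds for every star with central
dimension $n\geq2$ and $r$ one-dimensional leaves. For these stars we also
settle the generation problem over $\Z[v^{\pm1}]$ left open by Liu: the
quantum cluster algebra equals its upper algebra if and only if $n=2$ or
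$r\leq5$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a finite quiver without loops, with vertex set $\Gamma_0$ and
nonempty arrow set $\Gamma_1$. Cycles and multiple arrows are allowed. Fix
integers $d_i\geq1$ and put
\begin{equation}
\label{eq:pair}
 G=\prod_{i\in\Gamma_0}GL_{d_i}\times(\C^\times)^{\Gamma_1},\qquad
 N=\bigoplus_{a\in\Gamma_1}N_a,\qquad
 N_a=\Hom(\C^{d_{s(a)}},\C^{d_{t(a)}}),
\end{equation}
where the $a$th factor $\C^\times$, with coordinate $h_a$, scales $N_a$ by
$h_a^{-1}$. Cautis and Williams \cite{CW26} attach to $(G,N)$ a rigid
monoidal abelian category of Koszul-perverse sheaves. The Grothendieck ring of
its loop-graded version $\cC_\Gamma$ is the quantized $K$-theoretic Coulomb
branch of \cite{BFN18}, an algebra over $\Z[v^{\pm1}]$.

Liu \cite{Liu26} treats the star with a center of dimension $n\geq2$ and
$r\geq1$ leaves of dimension one, taking as gauge group the image $G_{n,r}$ of
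$G$ in $GL(N)$. The Grothendieck ring of the corresponding heart $\cC_{n,r}$
is identified there with an upper quantum cluster algebra $\cU_{n,r}$. The
main theorem of \cite{Liu26} says that $\cU_{n,r}$ equals the quantum cluster
algebra $\cA_{n,r}$ when $n=2$ or $r\leq5$, so that $\cC_{n,r}$ is a monoidal
categorification in those cases. The other cases are left open. We extend the
identification to all quivers, prove generation for all trees after an
explicit localization of the coefficients, and decide all the open cases.

The initial seed is as follows. Let $\omega_{i,k}$ be the $k$th fundamental
coweight of $GL_{d_i}$, and let $\gamma_a$ be the coweight of
$(\C^\times)^{\Gamma_1}$ of weight one on $N_a$ and weight zero on the other
summands. Put
\begin{equation}
\label{eq:coweights}
 \lambda_{i,k}=\omega_{i,k}+\sum_{s(a)=i}\gamma_a\quad(0\leq k\leq d_i),
 \qquad
 \zeta_i=\lambda_{i,d_i}-\sum_{t(a)=i}\gamma_a .
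\end{equation}
The mutable objects are the simple objects given by the trivial line bundle on
the orbit of $\gamma_a$, and by the trivial and the determinant line bundles
on the orbit of $\lambda_{i,k}$ for $0<k<d_i$. The frozen objects correspond
to the coweights $\zeta_i$, which act trivially on $N$, and to the characters
$\det_i$ and $h_a$. Let $\cA_\Gamma\subseteq\cU_\Gamma$ be the quantum cluster
algebra and the upper quantum cluster algebra of this seed, with frozen
variables inverted. For $\delta\geq1$ set
\[
 \Bbbk_\delta=\Z[v^{\pm1}]\bigl[(1-v^2)^{-1},(1-v^4)^{-1},\ldots,
 (1-v^{2\delta})^{-1}\bigr].
\]

\begin{theoremA}
For every quiver $\Gamma$ without loops and every dimension vector, the
classes of the initial objects define an isomorphism of
$\Z[v^{\pm1}]$-algebras
\[
 \cU_\Gamma\xrightarrow{\ \sim\ }K_0(\cC_\Gamma)
\]
with the following properties:
\begin{enumerate}[label=\textup{(\roman*)}]
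\item each quantum cluster variable is the class of a real simple object;
\item each quantum cluster monomial is the class of a simple object;
\item each exchange relation, in any seed, comes from a short exact sequence
in $\cC_\Gamma$.
\end{enumerate}
Suppose moreover that $\Gamma$ is a tree, and let $\delta$ be the smaller of
the two sums $\sum d_i$ over the classes of its bipartition. Then
\[
 \Bbbk_\delta\otimes\cA_\Gamma=\Bbbk_\delta\otimes\cU_\Gamma
 \simeq\Bbbk_\delta\otimes K_0(\cC_\Gamma).
\]
Thus $\cC_\Gamma$ is a monoidal categorification of $\cA_\Gamma$ over
$\Bbbk_\delta$. See Theorems~\ref{thm:upper} and~\ref{thm:tree}.
\end{theoremA}

\begin{theoremB}
Let $n\geq2$ and $r\geq1$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The algebras $\cA_{n,r}$ and $\cU_{n,r}$ coincide over
$\Bbbk_{\min(n,r)}$. Hence $\cC_{n,r}$ is a monoidal categorification of
$\cA_{n,r}$ over this ring.
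\item They coincide over $\Z[v^{\pm1}]$ if and only if $n=2$ or $r\leq5$.
\item If $3\leq n\leq r-3$, they differ even over $\Q[v^{\pm1}]$.
\end{enumerate}
In (ii) and (iii), whenever the two algebras differ, the class of the standard
representation of $GL_n$ lies outside the cluster algebra. See
Theorem~\ref{thm:obstruction} and Section~\ref{sec:conclusion}.
\end{theoremB}

The ``if'' part of (ii) is Liu's theorem. Its converse shows that the
equality in Theorem~A is false without some localization.

\subsection{Outline of the proof}

Section~\ref{sec:seed} shows that the Coulomb branch of $(G,N)$ is the
intersection of those of the pairs $(G,N_a)$. Its description by Laurent
conditions then follows from the theorem of Schrader and Shapiro for a single
arrow. In Section~\ref{sec:category} we deduce reality of the initial objects
from the case $N=0$. Each first mutation is a minuscule monopole operator with
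a two-term Laurent expansion. Positivity in the heart determines the signs in
this expansion, and the degrees of $r$-matrices determine the direction of the
exchange sequence. No further geometric computation is needed.

For a tree, reversing arrows shows that the cluster algebra contains the
monopole operators that shift a single variable. In Section~\ref{sec:trees} we
multiply these operators in all possible orders. The dressings obtained come
from an ideal that becomes the unit ideal when $v^2$ is not a root of unity of
small order.

Section~\ref{sec:obstruction} has to control all cluster variables, although
no list of them is available. We construct a tangent vector to the classical
Coulomb branch of the star along which the trace of the standard
representation has derivative $1$. The Hamiltonian derivation of the logarithm
of a cluster variable is diagonalizable with integer eigenvalues. This forces
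the variable to depend monomially on the coordinates of certain subtori.
Comparing these monomials to second order shows that its derivative along the
tangent vector is even, and is zero for a suitable tangent vector when
$n\leq r-3$. The parity argument uses a cycle of five pairs of leaves in which
consecutive pairs are disjoint.

\subsection{Related work}

The closest result is \cite{Liu26}, which contains Theorem~A(i)--(iii) for
stars. We use its normalization of the heart and its graded form of the
mutation theorem of \cite{CW19}, which in turn adapts \cite{KKKO18}. We also
take from it the plan of reversing arrows to find monopole operators in the
cluster algebra and of recovering characters from the largest one. The pairs
$(GL_n,0)$ and $(GL_2,\C^2)$ were categorified in \cite{CW19} and \cite{CW26}.

Schrader and Shapiro \cite{SS19} identify quiver Coulomb branches with
universally Laurent $X$-algebras and compute initial $A$-variables for
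unframed trees. They raise the question of categorification by
Koszul-perverse sheaves, to which Theorem~A is addressed. For Dynkin quivers
with strictly dominant dimension vector, Cautis and Vasserot \cite{CV26}
identify the classes of simple objects with a dual canonical basis, by means
of a functor from modules over affine quiver Hecke algebras. Our arguments do
not use that functor.

Generation of Coulomb branches by monopole operators is studied in
\cite{Wee19}. Proposition~\ref{prop:shuffle} is a shuffle computation in the
spirit of \cite[Lem.~2.18]{CW19} and \cite[Lem.~7.5]{Liu26}. Over a field with
generic parameters it is close to the generation theorem of Negu\c{t}
\cite{Neg23}, which Jindal and Negu\c{t} \cite{JN26} relate to Coulomb
branches. Our direct proof keeps track of the denominators.

Cluster algebras that differ from their upper algebras go back to
\cite{BFZ05}. The role of the ground ring and of reddening sequences is
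discussed in \cite{BMS18,Mil18}, and Moon and Wong \cite{MW22} use reduction
modulo $2$ to study cluster algebras of punctured surfaces. Our tangent vector
is suggested by the $K$-theoretic Hikita conjecture \cite{DK25}, although no
case of that conjecture is used.

\subsection{Conventions}

We put $q=v^{-1}$ and $[a]_+=\max(a,0)$. A \emph{unit} is a scalar $\pm v^m$,
and $f\doteq g$ means equality up to a unit. Cluster monomials may contain
negative powers of frozen variables. The loop shift satisfies
$[\sM\{1\}]=v[\sM]$. Central coweights count as minuscule.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Difference operators}

Let $T\subset G$ be the diagonal torus, with characters $w_{i,k}$ and $h_a$,
and let $W$ be the Weyl group. For $a\colon i\to j$ the weights of $N_a$ are
$w_{j,l}/(h_aw_{i,k})$. Let $\cD$ be the $\Z[q^{\pm1}]$-algebra generated by
the characters $\chi$ of $T$, by shifts $D^\lambda$ for $\lambda\in X_*(T)$,
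and by the inverses of $1-q^{2m}\alpha$ for roots $\alpha$, where
$D^\lambda\chi=q^{2\langle\chi,\lambda\rangle}\chi D^\lambda$. Write
$U_a=D^{\gamma_a}$ and $R_\lambda=\Z[q^{\pm1}][X^*(T)]^{W_\lambda}$. For a
representation $V$ of $G$ with weights $\chi$, put
\[
 \eu_\lambda(V)=\prod_\chi\ \prod_{0\leq j<-\langle\chi,\lambda\rangle}
 (1-q^{2j+1}\chi^{-1})\in R_\lambda .
\]
Localization embeds the quantized Coulomb branch $\cK(G,V)$ in $\cD$. We use
the following facts from \cite[Rem.~5.14 and Sec.~6]{BFN18} and
\cite[Sec.~2]{SS19}.

\begin{enumerate}[label=\textup{(K\arabic*)}]
\item One has $\cK(G,V\oplus V')\subseteq\cK(G,V)$. Each $\cK(G,V)$ is
filtered by dominant coweights, and its graded piece at $\lambda$ is free of
rank one over $R_\lambda$. The inclusion in $\cK(G,0)$ is filtered and acts on
this piece as multiplication by $\eu_\lambda(V)$.
\item For $\lambda$ dominant minuscule and $f\in R_\lambda$, the algebra
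$\cK(G,N)$ contains the monopole operator with dressing $f$,
\[
 M_\lambda[f]=\sum_{\sigma\in W/W_\lambda}\sigma\Biggl(
 \frac{f\,\eu_\lambda(N)}{\prod_{\langle\alpha,\lambda\rangle<0}(1-\alpha)}
 \,D^\lambda\Biggr).
\]
\item Put $\omega_{\mathbf n}=\sum_i\omega_{i,n_i}$ for $0\leq n_i\leq d_i$.
The algebra $\cK(\prod_iGL_{d_i},N)$ is generated by its monopole operators
with coweights $\omega_{\mathbf n}$ and
$\omega_{\mathbf n}-\omega_{\mathbf d}$ and arbitrary dressings
\cite[Prop.~2.3]{SS19}.
\end{enumerate}
Let $E_{i,k,\ell}$ be the monopole operator of $(G,0)$ with coweight
$\omega_{i,k}$ and dressing $(w_{i,1}\cdots w_{i,k})^\ell$. For $0<k<d_i$
these operators satisfy the Q-system \cite[Sec.~2]{CW19}
\begin{equation}
\label{eq:Q}
 E_{i,k,\ell-1}E_{i,k,\ell+1}
 =\kappa\,E_{i,k,\ell}^2+\kappa'E_{i,k-1,\ell}E_{i,k+1,\ell},
\end{equation}
where $\kappa,\kappa'$ are units whose values we shall not need.

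\subsection{The Koszul-perverse heart}

We normalize the loop-graded heart $\cC(G,V)$ as in \cite[Sec.~2]{Liu26}. That
normalization requires a central cocharacter of weight one on $V$, and a
homomorphism $\pi_1(G)\to\Z$ giving the parity of the dimensions of Schubert
cells. We take $\sum_a\gamma_a$ and $\sum_i(d_i-1)\operatorname{val}\det_i$,
both for $V=N$ and for $V=0$. Then $\cC_\Gamma=\cC(G,N)$ is a locally finite
rigid monoidal abelian category of finite length, and
$K_0(\cC_\Gamma)=\cK(G,N)$. It has the following properties.

\begin{enumerate}[label=\textup{(C\arabic*)}]
\item If $\lambda$ is dominant minuscule and $f$ is a $W_\lambda$-invariant
character, some simple object has class $\doteq M_\lambda[f]$
\cite[Thm.~4.1]{CW26}.
\item The inclusion $\cK(G,N)\subseteq\cK(G,0)$ is induced by an exact functor
$\cC(G,N)\to\cC(G,0)$, namely pushforward to the tautological bundle followed
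by restriction to its zero section \cite[Thm.~4.1]{CW26}. The target is the
regraded coherent Satake category. Its simple object of class
$\doteq E_{i,k,\ell}$ is real, that is, has simple square \cite[Sec.~2]{CW19}.
\item If $\sM,\sM'$ are simple and one of them is real, then $\sM*\sM'$ has
simple head and simple socle. It is simple if $[\sM]$ and $[\sM']$ commute up
to a power of $v$ \cite[Cor.~1.4]{CW26}.
\item For nonzero $\sM,\sM'$ there are nonzero maps
$r_{\sM,\sM'}\colon\sM*\sM'\to(\sM'*\sM)\{\Lambda(\sM,\sM')\}$, and
$\Lambda(\sM,\sM')+\Lambda(\sM',\sM)\geq0$; see \cite[Thm.~7.1]{CW26} and
\cite[Def.~4.1]{CW19}.
\end{enumerate}

\subsection{Quantum seeds and monoidal mutation}
\label{sec:seeds}

Let $\LL$ be a lattice with an integral skew form and a basis $(\alpha_j)$
indexed by mutable and frozen indices. Suppose given, for each mutable $k$, a
\emph{direction} $e_k=\sum_jb_{jk}\alpha_j$ such that
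$(e_k,\alpha_j)=\delta_{kj}$ for all $j$. The matrices $\widetilde B=(b_{jk})$
and $\Lambda=(2(\alpha_j,\alpha_{j'}))$ then satisfy
$\widetilde B^{\mathsf T}\Lambda=(2I\;0)$, so they form a compatible pair
\cite{BZ05}. Its quantum torus has a basis $Z_\alpha$ with
$Z_\alpha Z_\beta=v^{(\alpha,\beta)}Z_{\alpha+\beta}$. Put
\[
 \beta_k^\pm=\sum_j[\pm b_{jk}]_+\alpha_j,\qquad
 c_k=\beta_k^+-\alpha_k,\qquad s_k=(\alpha_k,\beta_k^-).
\]
Mutation at $k$ replaces $Z_{\alpha_k}$ by $Z_{c_k}+Z_{c_k-e_k}$. The upper
algebra $\cU$ is the intersection of the initial torus with the tori of the
adjacent seeds \cite[Thm.~5.1]{BZ05}; see \cite[Prop.~3.14]{Liu26} for the
coefficient ring $\Z[v^{\pm1}]$.

\begin{theorem}[{\cite[Thm.~4.34(ii)]{CW19}, \cite[Lems.~3.10 and 3.15]{Liu26}}]
\label{thm:propagation}
Suppose that $K_0(\cC_\Gamma)=\cU$ and $Z_{\alpha_j}=[\sM_j]$, where the
$\sM_j$ are real simple objects and the frozen ones are invertible. For a
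cluster monomial $Z_\beta$, let $\mathbf M(\beta)$ be the simple object of
class $Z_\beta$ provided by \textup{(C3)}. Suppose that for each mutable $k$
there are a simple object $\sM_k'$ and an exact sequence
\begin{equation}
\label{eq:ses}
 0\to\mathbf M(\beta_k^+)\{-1\}\to(\sM_k*\sM_k')\{-s_k\}
 \to\mathbf M(\beta_k^-)\to0 .
\end{equation}
Then statements \textup{(i)--(iii)} of Theorem~\textup{A} hold.
\end{theorem}

\section{The compatible pair and the Laurent charts}
\label{sec:seed}

\subsection{The lattice and its basis}

Let $\LL=X^*(T)\oplus X_*(T)$, with both summands isotropic and
$(p,x)=\langle p,x\rangle$. Write $p_{i,k},\bar p_a$ for the characters
$w_{i,k},h_a$ in additive notation and $x_{i,k},\bar x_a$ for the dual basis.
Thus $\gamma_a=-\bar x_a$ and $\omega_{i,k}=x_{i,1}+\dots+x_{i,k}$. Put
$\pi_{i,k}=p_{i,1}+\dots+p_{i,k}$.

The mutable indices are $u_a$ for $a\in\Gamma_1$, and $y_{i,k},z_{i,k}$ for
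$0<k<d_i$. Define
\begin{equation}
\label{eq:seed}
\begin{aligned}
 \alpha_{u_a}&=\gamma_a,&
 e_{u_a}&=p_{t(a),d_{t(a)}}-p_{s(a),1}-\bar p_a,\\
 \alpha_{y_{i,k}}&=\lambda_{i,k}+\pi_{i,k},&
 e_{y_{i,k}}&=x_{i,k+1}-x_{i,k},\\
 \alpha_{z_{i,k}}&=\lambda_{i,k},&
 e_{z_{i,k}}&=p_{i,k}-p_{i,k+1}+x_{i,k}-x_{i,k+1}.
\end{aligned}
\end{equation}
The frozen basis vectors are $\zeta_i$, $\pi_{i,d_i}$, and $\bar p_a$. We
write $\equiv$ for congruence modulo their span.

\begin{proposition}
\label{prop:pair}
These vectors $\alpha_j$ form a basis of $\LL$, and
$(e_k,\alpha_j)=\delta_{kj}$.
\end{proposition}

\begin{proof}
Their span contains every $\gamma_a$, hence every $\omega_{i,k}$, hence every
$\pi_{i,k}$. It also contains the $\bar p_a$, so it is $\LL$. Their number is
the rank of $\LL$.

For $a\colon i\to j$, the vector $e_{u_a}$ is a weight of $N_a$. It pairs to
$\delta_{ab}$ with $\gamma_b$ and to zero with every $\zeta_{i'}$. It pairs to
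$-1+1=0$ with $\lambda_{i,k}$ for $k>0$, and to zero with $\lambda_{j,k}$ for
$k<d_j$. The other pairings follow from
$(x_{i,k+1}-x_{i,k},\pi_{i,l})=(p_{i,k}-p_{i,k+1},\omega_{i,l})=\delta_{kl}$.
\end{proof}

This is the compatible pair defining $\cA_\Gamma$ and $\cU_\Gamma$. Use the
formulas for $\alpha_{y_{i,k}}$ and $\alpha_{z_{i,k}}$ also when $k=0$ or
$k=d_i$. Both vectors equal $\sum_{s(a)=i}\alpha_{u_a}$ for $k=0$, and both
are congruent to $\sum_{t(a)=i}\alpha_{u_a}$ for $k=d_i$. The exchange columns
are
\begin{gather}
\label{eq:columns}
 e_{y_{i,k}}=\alpha_{z_{i,k-1}}-2\alpha_{z_{i,k}}+\alpha_{z_{i,k+1}},\qquad
 e_{z_{i,k}}=-\alpha_{y_{i,k-1}}+2\alpha_{y_{i,k}}-\alpha_{y_{i,k+1}},\\
\label{eq:arrow-column}
 e_{u_a}\equiv(\alpha_{z_{i,1}}-\alpha_{y_{i,1}})
 +(\alpha_{z_{j,d_j-1}}-\alpha_{y_{j,d_j-1}})\qquad(a\colon i\to j).
\end{gather}
In \eqref{eq:arrow-column} a bracket is omitted when its vertex has dimension
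one.

\subsection{The theorems of Schrader and Shapiro}
\label{sec:SS}

Let $\cT$ be the quantum torus with basis $Y_\alpha$, $\alpha\in\LL$, and
product $Y_\alpha Y_\beta=(-v)^{(\alpha,\beta)}Y_{\alpha+\beta}$. The Whittaker
transforms of the factors of $G$ \cite[Eqs.~(4.24)--(4.25)]{SS19} embed $\cT$
in the fraction field of $\cD$, with
\begin{equation}
\label{eq:whittaker}
 Y_{\omega_{i,k}}\doteq E_{i,k,0},\qquad
 Y_{\omega_{i,k}+\pi_{i,k}}\doteq E_{i,k,1},\qquad
 Y_{\bar p_a}=h_a,\qquad Y_{\gamma_a}=U_a .
\end{equation}
Put $\Psi(X)=\prod_{m\geq0}(1-q^{2m+1}X)^{-1}$, so that
$\Psi(q^2X)=(1-qX)\Psi(X)$. With the conventions of \cite[Sec.~3.3]{Liu26},
let
\[
 \theta_k=\operatorname{Ad}_{\Psi(Y_{-e_k})},\qquad
 \cT_k=\theta_k^{-1}(\cT).
\]
A \emph{chart} consists of a basis $(Y_\alpha)$ of a quantum torus and a list
of directions. Its mutation at $k$ has basis $\theta_k^{-1}(Y_\alpha)$ and
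directions $-e_k$ and $e_l+[(e_l,e_k)]_+e_k$ for $l\neq k$.

Let $F\subseteq\Gamma_1$ be a forest and $N_F=\bigoplus_{a\in F}N_a$. Choose
Laurent monomials $m_i$ in the $h_b$ with $m_{s(a)}/m_{t(a)}=h_a$ for $a\in F$.
We call $m_iw_{i,k}$ and $h_b$ the \emph{split coordinates}. In these
coordinates $(\C^\times)^{\Gamma_1}$ acts trivially on $N_F$, and $e_{u_a}$
loses the term $\bar p_a$ for $a\in F$. The change multiplies $E_{i,k,1}$ by
$m_i^k$, so it respects \eqref{eq:whittaker}. Hence $\cK(G,N_F)$, and every
chart for the directions $y_{i,k}$, $z_{i,k}$, and $u_a$ with $a\in F$, is the
tensor product of its counterpart for the group $\prod_iGL_{d_i}$ with one
fixed quantum torus. The results of \cite{SS19} for unframed forests therefore
take the following form.

\begin{theorem}[Schrader--Shapiro]
\label{thm:SS}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item For a forest $F$, one has $\cK(G,N_F)=\cT\cap\bigcap_k\cT_k$, where $k$
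runs over all $y_{i,l}$, all $z_{i,l}$, and the $u_a$ with $a\in F$
\cite[Thm.~5.13]{SS19}.
\item Let $\Gamma$ be a tree and $H\subseteq\Gamma_1$. Let $\Gamma^H$ be
obtained by reversing the arrows $a\in H$ and inverting their coordinates
$h_a$. Put $\Theta_H=\prod_\chi\Psi(\chi^{-1})$, the product over the weights
of $\bigoplus_{a\in H}N_a$. The image of the initial chart of $\Gamma^H$ under
$f\mapsto\Theta_H^{-1}f\Theta_H$ is reached from the initial chart of $\Gamma$
by mutations \cite[Sec.~5.3, in particular Cor.~5.7, Prop.~5.11, and
Cor.~5.12]{SS19}.
\end{enumerate}
\end{theorem}

\subsection{Reduction to one arrow}

\begin{proposition}
\label{prop:intersection}
For every $\Gamma$,
\[
 \cK(G,N)=\bigcap_{a\in\Gamma_1}\cK(G,N_a)
 =\cT\cap\bigcap_{k\textup{ mutable}}\cT_k .
\]
\end{proposition}

\begin{proof}
A single arrow is a forest, so the second equality follows from
Theorem~\ref{thm:SS}(i). One inclusion in the first equality is part of (K1).
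For the other we use the leading-term method of \cite[Sec.~2]{SS19}.

The graded maps in (K1) are injective, so the filtration of each $\cK(G,N_a)$
is induced from that of $\cK(G,0)$. Let $f$ lie in every $\cK(G,N_a)$. Choose a
finite lower set of dominant coweights whose filtration piece contains $f$,
and a maximal element $\lambda$ of this set. The leading coefficient of $f$ at
$\lambda$, computed in $\cK(G,0)$, is divisible in $R_\lambda$ by each
$\eu_\lambda(N_a)$.

The ring $R_\lambda$ is factorial. The elements $\eu_\lambda(N_a)$ are pairwise
coprime, because each binomial factor of $\eu_\lambda(N_a)$ is irreducible and
involves $h_a$ but no other $h_b$. The leading coefficient is therefore
divisible by their product $\eu_\lambda(N)$. By (K1) we can subtract an element
of $\cK(G,N)$ and remove $\lambda$ from the lower set. Induction on the size of
that set finishes the proof.
\end{proof}

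\section{The monoidal seed and its mutations}
\label{sec:category}

\subsection{The initial objects}

The coweights $\gamma_a$, $\lambda_{i,k}$, and $\pm\zeta_i$ pair nonnegatively
with all weights of $N$. Their Euler factors are therefore $1$. In particular,
for all $\ell\in\Z$,
\begin{equation}
\label{eq:X}
 M_{\lambda_{i,k}}[(w_{i,1}\cdots w_{i,k})^\ell]
 =E_{i,k,\ell}\prod_{s(a)=i}U_a .
\end{equation}
By (C1) and \eqref{eq:whittaker}, there are simple objects $\sM_j$ with
$[\sM_j]\doteq Y_{\alpha_j}$. They are the objects of the introduction.

\begin{lemma}
\label{lem:real}
Every $\sM_j$ is real, and the frozen $\sM_j$ are invertible.
\end{lemma}

\begin{proof}
An object whose class is a unit multiple of a simple class is simple. For
frozen $j$, property (C1) also gives a simple object of class
$\doteq Y_{-\alpha_j}$. Its products with $\sM_j$ are thus shifts of the
monoidal unit.

In $\cC(G,0)$ the $U_a$ are, up to units, classes of invertible objects. By
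\eqref{eq:X} and (C2), for mutable $j$ the class $[\sM_j]^2$ is a unit multiple
of a simple class of $\cC(G,0)$. So the functor in (C2) takes $\sM_j*\sM_j$ to
a simple object. This functor is exact, and it kills no nonzero object because
it is injective on $K_0$. Hence $\sM_j*\sM_j$ is simple.
\end{proof}

Let $Z_\alpha\doteq Y_\alpha$ be the basis of $\cT$ determined by
$Z_{\alpha_j}=[\sM_j]$ and
$Z_\alpha Z_\beta=v^{(\alpha,\beta)}Z_{\alpha+\beta}$. Changing the loop shifts
of the $\sM_j$ multiplies $Z_\alpha$ by $v^{m(\alpha)}$, for an arbitrary
linear form $m\colon\LL\to\Z$. By Proposition~\ref{prop:pair}, the values
$m(e_k)$ can be prescribed freely. We fix the shifts so that
\[
 Y_{-e_k}=-\sigma_kZ_{-e_k}\qquad\text{with }\sigma_k\in\{1,-1\}.
\]
The automorphism $\theta_k$ fixes $Z_{\alpha_j}$ for $j\neq k$. If
$(e_k,c)=-1$, the difference equation for $\Psi$ gives
\begin{equation}
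\label{eq:theta}
 \theta_k^{-1}(Z_c)=Z_c(1+\sigma_kvZ_{-e_k})=Z_c+\sigma_kZ_{c-e_k},
 \qquad
 \theta_k(Z_c)=Z_c(1+\sigma_kvZ_{-e_k})^{-1}.
\end{equation}

\subsection{The first mutations}

\begin{lemma}
\label{lem:first}
For each mutable $k$ there is a simple object $\sM_k'$ of class
$\pm(Z_{c_k}+\sigma_kZ_{c_k-e_k})$.
\end{lemma}

\begin{proof}
We first find a simple object whose class has the form
\begin{equation}
\label{eq:two-terms}
 \kappa Z_c+\kappa'Z_{c-e_k},\qquad c\equiv c_k,\quad
 \kappa,\kappa'\text{ units}.
\end{equation}
For an index of type $z$ take \eqref{eq:X} with $\ell=2$, and for an index of
type $y$ take it with $\ell=-1$. The required form follows from \eqref{eq:Q}
and \eqref{eq:columns}.

For $k=u_a$ with $a\colon i\to j$, put
$\lambda=-\gamma_a+\lambda_{i,1}+\lambda_{j,d_j-1}$, omitting the summand
belonging to a vertex of dimension one. Since $i\neq j$, this coweight is
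dominant minuscule, and $\lambda\equiv c_k$ by \eqref{eq:arrow-column}. It
pairs nonnegatively with the weights of $N_b$ for $b\neq a$. Its pairing with
$w_{j,l}/(h_aw_{i,l'})$ is $-1+\mathbf 1_{l'>1}+\mathbf 1_{l<d_j}$. Therefore
\[
 \eu_\lambda(N)=1-qh_aw_{i,1}/w_{j,d_j}.
\]
Expanding this factor writes $M_\lambda[1]$ as a sum of two monopole operators
of $(G,0)$, each of which is a product over the factors of $G$. By
\eqref{eq:whittaker} they are unit multiples of $Y_\lambda$ and
$Y_{\lambda-e_k}$. Now (C1) gives \eqref{eq:two-terms}.

By Proposition~\ref{prop:intersection}, the class \eqref{eq:two-terms} lies in
$\cT_k$. Subtracting $\kappa\theta_k^{-1}(Z_c)$ shows that
$(\kappa'-\sigma_k\kappa)Z_{c-e_k}\in\cT_k$. By \eqref{eq:theta}, no nonzero
scalar multiple of $\theta_k(Z_{c-e_k})$ lies in $\cT$. Hence
$\kappa'=\sigma_k\kappa$. It remains to convolve with frozen objects and apply
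a loop shift. This rescales both terms equally, since frozen vectors are
orthogonal to $e_k$.
\end{proof}

\subsection{The upper algebra and all mutations}

\begin{theorem}
\label{thm:upper}
All signs $\sigma_k$ are $1$, and $K_0(\cC_\Gamma)=\cU_\Gamma$. Statements
\textup{(i)--(iii)} of Theorem~\textup{A} hold.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:real} and (C3), each initial cluster monomial $Z_\beta$ is
the class of a simple object $\mathbf M(\beta)$. Distinct monomials give
objects that are not shifts of one another. Put $s=s_k$. Since
$(\alpha_k,\beta_k^+)=s-1$, Lemma~\ref{lem:first} gives
\[
 [\sM_k*\sM_k']=\pm\bigl(v^{s-1}Z_{\beta_k^+}+\sigma_kv^sZ_{\beta_k^-}\bigr),
 \qquad
 [\sM_k'*\sM_k]=\pm\bigl(v^{1-s}Z_{\beta_k^+}+\sigma_kv^{-s}Z_{\beta_k^-}\bigr).
\]
Composition multiplicities are nonnegative, so the outer sign and $\sigma_k$
are both positive. By \eqref{eq:theta}, $\cT_k$ is then the torus of the seed
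mutated at $k$. Proposition~\ref{prop:intersection} and
\cite[Thm.~5.1]{BZ05} give $K_0(\cC_\Gamma)=\cU_\Gamma$.

The two products have length two, have simple head and socle by (C3), and are
not shifts of one another. So each $r$-matrix between them maps the head of
its source onto the socle of its target. We now use the degree argument from
the proof of \cite[Thm.~4.34]{CW19}. Suppose that the head of $\sM_k*\sM_k'$
is $\mathbf M(\beta_k^+)\{s-1\}$. Then $\Lambda(\sM_k,\sM_k')=2s-2$. The head
of $\sM_k'*\sM_k$ is then $\mathbf M(\beta_k^-)\{-s\}$, which gives
$\Lambda(\sM_k',\sM_k)=-2s$. The sum is negative, contrary to (C4). Hence
$\mathbf M(\beta_k^+)\{s-1\}$ is the socle, and \eqref{eq:ses} is exact. Apply
Theorem~\ref{thm:propagation}.
\end{proof}

\begin{lemma}
\label{lem:intrinsic}
Let $(Y'_\alpha)$ and $(e'_k)$ form the chart reached by some sequence of
mutations. Up to units, the cluster monomials of the corresponding seed are
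the $Y'_\alpha$ with $(e'_k,\alpha)\geq0$ for all $k$. In particular,
$\cA_\Gamma$ depends only on the mutation class of the initial chart.
\end{lemma}

\begin{proof}
Comparing products gives $Y_\alpha=(-1)^{R(\alpha)}v^{m(\alpha)}Z_\alpha$,
where $m$ is linear and $R(\alpha+\beta)=R(\alpha)+R(\beta)+(\alpha,\beta)$
modulo $2$. By Theorem~\ref{thm:upper}, $m=0$ and $R=1$ on every direction.
Mutation of directions preserves both conditions \cite[Lem.~3.12]{Liu26}. So
\eqref{eq:theta} holds with positive sign in every chart. The mutated
directions are dual to the basis obtained by replacing $\alpha_k$ with $c_k$.
By induction, the variables of each seed are unit multiples of the
$Y'_{\alpha'_j}$, for a basis satisfying $(e'_k,\alpha'_j)=\delta_{kj}$. The
assertion follows.
\end{proof}

\section{Generation for trees}
\label{sec:trees}

In this section $\Gamma$ is a tree, $\delta$ is as in Theorem~A, and $w_{i,k}$
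denotes the split coordinates of Section~\ref{sec:SS}. They differ from the
original ones by frozen monomials. Put $D_{i,k}=D^{x_{i,k}}$ and
\[
 \mathsf E_{i,\ell}=M_{\omega_{i,1}}[w_{i,1}^\ell]
 =\sum_{k=1}^{d_i}w_{i,k}^\ell\,
 \frac{\prod_{a\colon i\to j}\prod_{l=1}^{d_j}(1-qw_{i,k}/w_{j,l})}
      {\prod_{l\neq k}(1-w_{i,l}/w_{i,k})}\,D_{i,k}.
\]

\subsection{Operators shifting one variable}

\begin{proposition}
\label{prop:E}
The algebra $\cA_\Gamma$ contains $\mathsf E_{i,\ell}$ for all $i\in\Gamma_0$
and $\ell\in\Z$.
\end{proposition}

\begin{proof}
Let $H$ be the set of arrows leaving $i$. The difference equation for $\Psi$
gives $\mathsf E_{i,\ell}=\Theta_H^{-1}E_{i,1,\ell}\Theta_H$.
Theorem~\ref{thm:SS}(ii) and Lemma~\ref{lem:intrinsic} give
$\cA_\Gamma=\Theta_H^{-1}\cA_{\Gamma^H}\Theta_H$. We may therefore assume that
$i$ is a sink, and must show that $E_{i,1,\ell}\in\cA_\Gamma$. For $d_i=1$ this
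is an initial cluster monomial up to a unit.

For $d_i>1$ we follow \cite[Prop.~7.3]{Liu26}. The indices $z_{i,k}$ are
pairwise nonadjacent, and so are the $y_{i,k}$. Mutate at all indices of one of
these two families and interchange the letters $y$ and $z$ at $i$. The matrix
mutation rule shows that the mutable parts of the columns \eqref{eq:columns} at
$i$ are restored. Hence the step can be repeated in either direction.

Suppose that the variables at $i$ are $E_{i,k,\ell-1}$ and $E_{i,k,\ell}$, up
to units and frozen monomials. By \eqref{eq:X}, $E_{i,k,\ell+1}$ lies in
$\cU_\Gamma$. By \eqref{eq:Q}, it is a sum of two Laurent monomials which
agree, up to units and frozen factors, with those in the mutation of
$E_{i,k,\ell-1}$. Subtract a multiple of the mutated variable so as to cancel
one of them. The remainder is a Laurent polynomial $g$ in the frozen variables
times a monomial with exponent $-1$ at the mutated index. It is Laurent in the
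new seed only if the exchange binomial divides $g$. The exchange column has a
nonzero mutable part, so $g=0$. Thus $E_{i,k,\ell+1}$ is the new variable up to
a unit and a frozen monomial. The same argument lowers $\ell$.
\end{proof}

\subsection{Products in all orders}

\begin{proposition}
\label{prop:shuffle}
Let $0\leq n_i\leq d_i$, and let $f$ be a Laurent polynomial in the $w_{i,k}$
with $k\leq n_i$, symmetric at each vertex. Then $M_{\omega_{\mathbf n}}[f]$
belongs to the $\Bbbk_\delta$-algebra generated by the $\mathsf E_{i,\ell}$.
\end{proposition}

\begin{proof}
List these variables in some order as $z_1,\ldots,z_p$, and let $i_b$ be the
vertex of $z_b$. Define a linear map on $\Bbbk_\delta[z^{\pm1}]$ by
\[
 \langle z_1^{\ell_1}\cdots z_p^{\ell_p}\rangle
 =\mathsf E_{i_1,\ell_1}\cdots\mathsf E_{i_p,\ell_p}.
\]
Expanding $\langle g\rangle$ gives a sum over sequences $(i_b,k_b)$. In each
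term $g$ is evaluated at $z_b=q^{2e}w_{i_b,k_b}$, where $e$ counts the earlier
occurrences of $(i_b,k_b)$. Take
\[
 g=g_0\prod_{b<c,\ i_b=i_c}(1-q^2z_b/z_c).
\]
The product kills every sequence with a repeated entry. For the remaining
sequences it cancels exactly those denominators which have been shifted by an
earlier factor.

Two entries $b<c$ at adjacent vertices contribute the numerator $1-qz_b/z_c$ if
$i_b\to i_c$, and $1-q^{-1}z_c/z_b$ if $i_c\to i_b$. Each of these is
$z_c-qz_b$ times a signed monomial. The factors involving an unselected
variable are those of $M_{\omega_{\mathbf n}}$. Absorbing the monomials in
$g_0$ and grouping sequences by their underlying sets, we obtain the operators
\begin{equation}
\label{eq:shuffle}
 M_{\omega_{\mathbf n}}[\mathsf S(g_0\Pi)],\qquad
 \Pi=\prod_{\substack{b<c\\ i_b,\,i_c\text{ adjacent}}}(z_c-qz_b),\qquad
 \mathsf S(g)=\sum_{\sigma\in\prod_i\mathfrak S_{n_i}}\sigma\Biggl(
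 \frac{g}{\prod_i\prod_{k<l\leq n_i}(1-w_{i,l}/w_{i,k})}\Biggr),
\end{equation}
for arbitrary $g_0$. The operator $\mathsf S$ does not depend on the chosen
order, since reordering changes the remaining denominator only by a signed
monomial. Weyl's denominator formula gives $\mathsf S(f)=f$. It therefore
suffices to show that the polynomials $\Pi$, over all orders, generate the unit
ideal.

Suppose they lie in a maximal ideal, and work in its residue field. Draw an
edge $z\to z'$ when $z$ and $z'$ lie at adjacent vertices and $z'=qz$. A simple
directed cycle alternates between the two classes of the bipartition. Its length
is thus $2j$ with $j\leq\delta$, and it forces $q^{2j}=1$. This is impossible
over $\Bbbk_\delta$. So there is an order in which $z'$ precedes $z$ whenever
$z\to z'$. For that order $\Pi$ is nonzero in the residue field, a
contradiction.
\end{proof}

\begin{theorem}
\label{thm:tree}
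One has $\Bbbk_\delta\otimes\cA_\Gamma=\Bbbk_\delta\otimes\cU_\Gamma$.
\end{theorem}

\begin{proof}
By Propositions~\ref{prop:E} and~\ref{prop:shuffle}, the left side contains
$M_{\omega_{\mathbf d}}[f]=fD^{\omega_{\mathbf d}}$ for every symmetric $f$.
Since $\omega_{\mathbf d}=\sum_i\zeta_i$, the shift $D^{\omega_{\mathbf d}}$ is
a frozen monomial up to a unit. Hence the left side contains $R_0$.

As an $R_0$-module, $R_{\omega_{\mathbf n}}$ is spanned by the dressings in
Proposition~\ref{prop:shuffle}. We thus obtain all
$M_{\omega_{\mathbf n}}[f]$, and also all
$M_{\omega_{\mathbf n}-\omega_{\mathbf d}}[f]
=M_{\omega_{\mathbf n}}[f]D^{-\omega_{\mathbf d}}$. By (K3) these generate
$\cK(\prod_iGL_{d_i},N)$. The complementary quantum torus of
Section~\ref{sec:SS} is spanned by frozen monomials, because its exponents are
orthogonal to all directions. Theorem~\ref{thm:upper} completes the proof.
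\end{proof}

\section{The obstruction to integral generation}
\label{sec:obstruction}

\subsection{The classical limit}

We turn to the star, in the coordinates of \cite[Sec.~7.2]{Liu26}. The torus of
$G_{n,r}$ has characters $w_1,\ldots,w_n,h_2,\ldots,h_r$. Put $h_1=1$ and
$\mathsf d=w_1\cdots w_n$. The shifts are
$D^\lambda=\prod_iD_i^{\mu_i}\prod_aU_a^{\nu_a}$ for $\lambda=(\mu;\nu)$, where
\[
 D_1\cdots D_n=U_1\cdots U_r,\qquad
 \langle w_i/h_a,\lambda\rangle=\mu_i+\nu_a .
\]
Up to sign, the frozen variables are $\mathsf d,h_2,\ldots,h_r$. By
\cite[Thm.~5.5 and Lem.~7.11]{Liu26} and \cite[Prop.~2.3]{SS19}, for all $n$
and $r$ the algebra $\cU_{n,r}$ is generated by the operators
\begin{equation}
\label{eq:M}
 M_{k,S,f}=\sum_{|I|=k}f(w_I;w_{I^c})\,
 \frac{\prod_{a\in S}\prod_{j\notin I}(1-qh_a/w_j)}
      {\prod_{i\in I,\,j\notin I}(1-w_j/w_i)}\,D_IU_S^{-1}.
\end{equation}
Here $0\leq k\leq n$, $S\subseteq[1,r]$, $D_I=\prod_{i\in I}D_i$, and
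$U_S=\prod_{a\in S}U_a$. The Laurent polynomial $f$ has coefficients in
$\Z[q^{\pm1},h^{\pm1}]$ and is symmetric in each of its two groups of
variables.

Let $\overline{\cU}$ be the commutative ring obtained by putting $q=1$ in these
difference operators. We use the same letter for an element of $\cU_{n,r}$ and
for its image. The limit of $(ff'-f'f)/(q^2-1)$ is the Poisson bracket
\begin{equation}
\label{eq:bracket}
 \{cD^\lambda,c'D^{\lambda'}\}
 =(c\,\partial_\lambda c'-c'\,\partial_{\lambda'}c)D^{\lambda+\lambda'},
 \qquad\partial_\lambda\chi=\langle\chi,\lambda\rangle\chi .
\end{equation}
It preserves $\overline{\cU}$, since commutators are divisible by $q^2-1$ in
the torus of every seed.

We use only two properties of cluster variables. The \emph{support} of an
element is the set of $\lambda$ such that $D^\lambda$ occurs in it.

\begin{lemma}
\label{lem:variable}
Let $x$ be a cluster variable.
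\begin{enumerate}[label=\textup{(\roman*)}]
\item The pairings $\langle\mathsf d,\lambda\rangle$ and
$\langle h_a,\lambda\rangle$ are constant on the support of $x$.
\item For each $f\in\overline{\cU}$ there is a finite set $J\subset\Z$ with
$\prod_{j\in J}(\{x,-\}-jx)\,f=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds because $x$ commutes with each frozen variable up to a power of
$q$. For (ii), lift $f$ to $\cU_{n,r}$ and expand it in a cluster containing
$x$. This gives $f=\sum_{j\in J}f_j$ with $xf_j=q^{2j}f_jx$. The operators
$g\mapsto(xg-q^{2j}gx)/(q^2-1)$ commute and preserve $\cU_{n,r}$. The $j$th
kills $f_j$, so their product kills $f$. At $q=1$ they become $\{x,-\}-jx$.
\end{proof}

\subsection{A tangent vector}

Fix $m$ with $3\leq m\leq\min(n,r-3)$. Introduce variables $\Delta_j$ for
$m<j\leq n$, and put
\begin{gather*}
 B=\Z\bigl[w_j^{\pm1},\ \Delta_j^{\pm1},\ (1-w_j)^{-1},\ (w_j-w_{j'})^{-1}
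 :m<j,j'\leq n,\ j\neq j'\bigr],\\
 P=B[[w_1-1,\ldots,w_m-1,h_2-1,\ldots,h_r-1]]^{\mathfrak S_m}.
\end{gather*}
The ring $B$ is a domain in which $2$ is not invertible. The ring $P$ is the
power series ring over $B$ in the $h_a-1$ and the elementary symmetric
polynomials $\varepsilon_1,\ldots,\varepsilon_m$ of the $w_i-1$. Define
\[
 \tau\colon P\to B[\epsilon]/(\epsilon^2),\qquad
 h_a\mapsto1,\quad\varepsilon_1\mapsto\epsilon,\quad
 \varepsilon_2\mapsto-\epsilon,\quad\varepsilon_j\mapsto0\ \ (j\geq3).
\]
We measure the order of a series by total degree in the $w_i-1$ and $h_a-1$.
Then $\tau$ sends series of positive order into $\epsilon B$, and it kills
series of order at least three.

Let $\Xi$ be the abelian group generated by $D,u_1,\ldots,u_r$ with the
relation $D^m=u_1\cdots u_r$. It is free on $D,u_2,\ldots,u_r$. Consider the
substitution
\[
 \psi\colon\quad D_i\mapsto D\ \ (i\leq m),\qquad
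 D_j\mapsto\Delta_j\prod_{i\leq m}(1-w_i/w_j)\ \ (j>m),\qquad
 U_a\mapsto u_a\ \ (a\geq2).
\]
It sends $U_1$ to $u_1\prod_{j>m}\psi(D_j)$. For $f\in\overline{\cU}$, let
$f^\flat$ be the coefficient of $1\in\Xi$ in $\psi(f)$.

\begin{proposition}
\label{prop:tangent}
One has $\psi(\overline{\cU})\subseteq P[\Xi]$, and $\Phi_m(f)=\tau(f^\flat)$
defines a ring homomorphism $\overline{\cU}\to B[\epsilon]/(\epsilon^2)$. It
maps the frozen variables and their inverses into $B$, whereas
\begin{equation}
\label{eq:wilson}
 \Phi_m(w_1+\dots+w_n)=m+\sum_{j>m}w_j+\epsilon .
\end{equation}
\end{proposition}

\begin{proof}
Let $s=|S|$ and $u_S=\prod_{a\in S}u_a$. The element $\psi(M_{k,S,f})$ is a
combination of the $D^pu_S^{-1}$ with $0\leq p\leq m$. The coefficient of
$D^pu_S^{-1}$ has the form
\[
 \sum_{I\subseteq[1,m],\ |I|=p}g_I\,
 \frac{\prod_{a\in S}\prod_{j\in[1,m]\setminus I}(1-h_a/w_j)}
      {\prod_{i\in I,\ j\in[1,m]\setminus I}(1-w_j/w_i)},
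\]
where the $g_I$ are power series over $B$ with $\sigma(g_I)=g_{\sigma(I)}$ for
$\sigma\in\mathfrak S_m$. Multiplying by the Vandermonde polynomial gives an
alternating series, which is divisible by that polynomial. So the coefficient
lies in $P$, and counting degrees shows that its order is at least
$(s-p)(m-p)$.

Define a homomorphism $\operatorname{ht}\colon\Xi\to\Z$ by
$\operatorname{ht}(D)=r$ and $\operatorname{ht}(u_a)=m$. Then
\[
 \operatorname{ht}(D^pu_S^{-1})=p(r-m)-m(s-p).
\]
Suppose first that $(s-p)(m-p)\leq0$, so that $s\leq p$ or $p=m$. The height is
then positive unless $(p,s)$ is $(0,0)$ or $(m,r)$, and in those two cases
$D^pu_S^{-1}=1$. Suppose next that $(s-p,m-p)$ is $(1,1)$, $(2,1)$, or
$(1,2)$. Since $r-m\geq3$, the height is at least $2m-3$, $m-3$, or $2m-6$,
respectively, so it is nonnegative. In all other cases $\tau$ kills the
coefficient.

Consequently $\tau\psi$ sends each generator to an element
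$g+\epsilon g'$ with $g,g'\in B[\Xi]$, where $g$ is supported on
$\{1\}\cup\{\operatorname{ht}>0\}$ and $g'$ on $\{\operatorname{ht}\geq0\}$.
Such elements form a subring, on which the coefficient of $1$ is
multiplicative. Thus $\Phi_m$ is a homomorphism. The last assertions follow
from $w_1\cdots w_m=1+\sum_j\varepsilon_j$ and
$w_1+\dots+w_m=m+\varepsilon_1$.
\end{proof}

\subsection{Restriction to subtori}

Let $A=(A_1,\ldots,A_m)$ be a list of disjoint nonempty subsets of $[1,r]$. Let
$T_A$ be the subtorus given by $w_i=h_a$ for $a\in A_i$. The $w_j$ restrict to
distinct characters of $T_A$. Hence the coefficients of elements of
$\overline{\cU}$ lie in the local ring of the ambient torus at the generic
point of $T_A$. Write $\mathfrak p$ for its maximal ideal, and put
\[
 o(\lambda)=\sum_{i\leq m}\ \sum_{a\in A_i}[-\mu_i-\nu_a]_+ .
\]
In any element of $\overline{\cU}$, the coefficient of $D^\lambda$ lies in
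$\mathfrak p^{o(\lambda)}$. Indeed, this is visible in \eqref{eq:M}, and $o$ is
subadditive.

The cocharacters of $T_A$ are the $\lambda$ with $\mu_i+\nu_a=0$ for all
$a\in A_i$. Define
\[
 \rho_A\Bigl(\sum_\lambda c_\lambda D^\lambda\Bigr)
 =\sum_{\lambda\in X_*(T_A)}c_\lambda|_{T_A}\,D^\lambda
 \ \in\ \Q(T_A)[X_*(T_A)],
\]
and give the target the bracket \eqref{eq:bracket}. Call an element of
$\overline{\cU}$ \emph{even} if $\sum_i\sum_{a\in A_i}(\mu_i+\nu_a)$ is even on
its support. The even elements form a Poisson subalgebra.

\begin{lemma}
\label{lem:poisson}
On even elements, $\rho_A$ is a homomorphism of Poisson algebras.
\end{lemma}

\begin{proof}
Take terms $cD^\lambda$ and $c'D^{\lambda'}$ of two even elements, with
$\lambda+\lambda'\in X_*(T_A)$. If $\lambda\in X_*(T_A)$, then
$\partial_\lambda$ and $\partial_{\lambda'}$ are tangent to $T_A$, so product
and bracket commute with restriction. Otherwise
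\[
 o(\lambda)+o(\lambda')=\sum_i\sum_{a\in A_i}|\mu_i+\nu_a|
\]
is positive and even. Then the product has coefficient in $\mathfrak p^2$ and
the bracket has coefficient in $\mathfrak p$. Both restrict to zero.
\end{proof}

We apply this in two situations.
\begin{enumerate}[label=\textup{(\Roman*)}]
\item $m=3$, and $A_1,A_2,A_3$ partition $[1,6]$ into pairs, with $1\in A_1$.
The coordinates on $T_A$ are $w_2,\ldots,w_n$ and the $h_a$ with $a>6$.
\item $m=n$, and each $A_i$ has one element. The coordinates on $T_A$ are
$h_2,\ldots,h_r$.
\end{enumerate}

\begin{proposition}
\label{prop:monomial}
Let $x$ be a cluster variable and $y=x^\flat|_{T_A}$. In case \textup{(I)},
$w_i\,\partial y/\partial w_i\in\Z y$ for $i=2,3$, the $\Delta_j$ being held
fixed. In case \textup{(II)}, $y$ is a constant multiple of a Laurent monomial.
\end{proposition}

\begin{proof}
We may assume $y\neq0$. By Lemma~\ref{lem:variable}(i), every element of the
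support of $x$ then has the form $(\mu;0)$, and in case (II) it also satisfies
$\sum_i\mu_i=0$. Thus $x$ is even. The terms contributing to $x^\flat$ are
those with $\mu_1+\dots+\mu_m=0$. Among them, those with some $\mu_i\neq0$,
$i\leq m$, have $o(\lambda)>0$ and vanish on $T_A$. Hence $y$ is the Taylor
expansion of $\rho_A(x)$, written in the variables
\[
 \Delta_j=D_j\prod_{i\leq m}(1-w_i/w_j)^{-1}.
\]
We identify $y$ with $\rho_A(x)$.

Consider the derivation $y^{-1}\{y,-\}$ of the fraction field of
$\Q(T_A)[X_*(T_A)]$. The sum of its eigenspaces with integer eigenvalues is a
$\Z$-graded domain. Rational functions of the $h_a$ have degree zero, and
$\mathsf d$ is homogeneous by Lemma~\ref{lem:variable}(i). The derivation kills
$y$, so Lemmas~\ref{lem:variable}(ii) and~\ref{lem:poisson} show that
$\rho_A(f)$ belongs to this graded domain for every even $f$.

For $i\leq m$, the operators $M_{1,A_i,1}$ and
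$M_{n-1,[1,r]\setminus A_i,1}$ are even in both cases. Each has exactly one
term with shift in $X_*(T_A)$, and we find
\begin{align*}
 \rho_A(M_{1,A_i,1})&=(-1)^{n-1}w_i^n\mathsf d^{-1}V_i,\qquad
 V_i=\prod_{j\neq i}(1-w_i/w_j)^{|A_i|-1}D_iU_{A_i}^{-1},\\
 \rho_A(M_{n-1,[1,r]\setminus A_i,1})&=
 \frac{\prod_{a\notin A_i}(1-h_a/w_i)}{\prod_{j\neq i}(1-w_i/w_j)}\,
 D_i^{-1}U_{A_i}.
\end{align*}
On $T_A$, the product of these two elements is $\mathsf d^{-1}$ times a nonzero
rational function of the $h_a$. It is therefore homogeneous. In a $\Z$-graded
domain the factors of a nonzero homogeneous element are homogeneous. So $V_i$
is homogeneous, which means that
\begin{equation}
\label{eq:eigen}
 V_i^{-1}\{V_i,y\}\in\Z y .
\end{equation}

In case (I), let $i\in\{2,3\}$. The derivation $V_i^{-1}\{V_i,-\}$ acts on
$\Q(T_A)$ as $w_i\partial_{w_i}$. It kills each $\Delta_j$, because
\[
 \frac{\{V_i,\Delta_j\}}{V_i\Delta_j}
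 =-(w_i\partial_{w_i}+w_j\partial_{w_j})\log(1-w_i/w_j)=0 .
\]
Thus \eqref{eq:eigen} is the assertion.

In case (II), let $a\geq2$. If $A_i=\{a\}$, then \eqref{eq:eigen} says that
$h_a\partial_{h_a}y\in\Z y$. If $a$ lies in no $A_i$, use instead the even
elements $U_a$ and $M_{0,\{a\},1}$. Their product restricts to a nonzero
function of the $h_b$. So $U_a$ is homogeneous, and again
$h_a\partial_{h_a}y\in\Z y$. Hence $y$ is a multiple of a monomial.
\end{proof}

\subsection{Comparison to second order}

\begin{theorem}
\label{thm:obstruction}
Let $n\geq3$ and $r\geq6$. Suppose that
$g(v)(w_1+\dots+w_n)\in\cA_{n,r}$ for some $g\in\Z[v^{\pm1}]$. Then $g(1)$ is
even. If $n\leq r-3$, then $g(1)=0$.
\end{theorem}

\begin{proof}
Let $x$ be a cluster variable, and write $\Phi_m(x)=b+c\epsilon$. We show that
$c\in2B$ when $m=3$, and that $c=0$ when $m=n\leq r-3$. By
Proposition~\ref{prop:tangent}, the image of $\cA_{n,r}$ then lies in the
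subring $B+2\epsilon B$, or in $B$, respectively. The theorem follows from
\eqref{eq:wilson}, since $2B\cap\Z=2\Z$.

\emph{The case $m=3$.} Given a partition $A$ as in (I), put
$\xi=\mathbf 1_{A_2}-\mathbf 1_{A_3}\in\Z^{[2,6]}$. These vectors generate the
lattice $L$ of integer vectors with coordinate sum zero. Consider the curve in
$T_A$ given by
\[
 (w_1,w_2,w_3)=(1,t,t^{-1}),\qquad
 h_a=t^{\xi_a}\ \ (2\leq a\leq6),\qquad h_a=1\ \ (a>6).
\]
By Proposition~\ref{prop:monomial}, $x^\flat$ restricts on it to $bt^{k_\xi}$
for some $k_\xi\in\Z$. On the other hand, along this curve
$\varepsilon_1=-\varepsilon_2=t-2+t^{-1}$ and $\varepsilon_3=0$. Therefore
\[
 bt^{k_\xi}=\sum_\eta p_\eta t^{\langle\eta,\xi\rangle}+c\,(t-2+t^{-1})
 \pmod{(t-1)^3}.
\]
Here $\sum_\eta p_\eta h^\eta\in B[h_2,\ldots,h_6]$ is the second-order Taylor
polynomial of the restriction of $x^\flat$ to $w_1=w_2=w_3=1$ and $h_a=1$ for
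$a>6$. It does not depend on $A$. Applying $t\partial_t$ once and twice at
$t=1$ gives
\begin{equation}
\label{eq:jets}
 bk_\xi=\sum_\eta p_\eta\langle\eta,\xi\rangle,\qquad
 bk_\xi^2=\sum_\eta p_\eta\langle\eta,\xi\rangle^2+2c .
\end{equation}
If $b\neq0$, the first equation shows that $\xi\mapsto k_\xi$ extends to a
linear form $k\colon L\to\Z$. If $b=0$, put $k=0$. In either case
\[
 \beta(\xi,\xi')=\sum_\eta p_\eta\langle\eta,\xi\rangle\langle\eta,\xi'\rangle
 -b\,k(\xi)k(\xi')
\]
is a symmetric bilinear form on $L$ with values in $B$. By \eqref{eq:jets},
$\beta(\xi,\xi)=-2c$ for every $\xi$ coming from a partition.

For distinct $a,a'\in[2,6]$, let
$\xi_{aa'}=\mathbf 1_{\{a\}}-\mathbf 1_{\{a'\}}$ and
$\beta_{aa'}=\beta(\xi_{aa'},\xi_{aa'})$. If the pairs $\{a,a'\}$ and
$\{e,e'\}$ are disjoint, both vectors $\xi_{aa'}\pm\xi_{ee'}$ come from
partitions. Adding the two resulting equations and cancelling $2$ gives
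\[
 \beta_{aa'}+\beta_{ee'}=-2c .
\]
Consecutive pairs in the cycle $23,45,26,34,56$ are disjoint. The cycle has odd
length, so $\beta_{23}=-c$. By symmetry every $\beta_{aa'}$ equals $-c$.
Finally,
\[
 -c=\beta_{23}+\beta_{24}-\beta_{34}=2\beta(\xi_{23},\xi_{24})\in2B .
\]

\emph{The case $m=n\leq r-3$.} Now $B=\Z$. Work over $\Q$, and put
$\xi_a=\log h_a$ and $p_j=\sum_i(\log w_i)^j$; thus $\xi_1=0$. Modulo terms of
order three, $\varepsilon_1=p_1+p_2/2$ and $\varepsilon_2=(p_1^2-p_2)/2$. Hence
\[
 x^\flat=b+F_1(\xi,p_1)+F_2(\xi,p_1)+\tfrac c2\,p_2+\cdots,
\]
where $F_j$ is a form of degree $j$. By Proposition~\ref{prop:monomial}, the
restriction to any $T_A$ of type (II) is $b$ times the exponential of a linear
form. Its quadratic part is therefore the restriction of $F_1^2/(2b)$ if
$b\neq0$, and is zero if $b=0$. So there are a scalar $\kappa$, a linear form
$G_1$, and a quadratic form $G_2$ such that
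\[
 c\sum_{a\in I}\xi_a^2=\kappa\,\xi_I^2+G_1(\xi)\,\xi_I+G_2(\xi),
 \qquad\xi_I=\sum_{a\in I}\xi_a,
\]
for every $n$-element subset $I\subset[1,r]$. Subtract the identities for
$I=J\cup\{a\}$ and $I=J\cup\{a'\}$, and divide by $\xi_a-\xi_{a'}$. This gives
\[
 c\,(\xi_a+\xi_{a'})=\kappa\,(2\xi_J+\xi_a+\xi_{a'})+G_1(\xi).
\]
Since $0<n-1<r-2$, we can vary $J$ with $a,a'$ fixed, which gives $\kappa=0$.
Varying $a'$ then gives $c=0$.
\end{proof}

\section{Monoidal categorification}
\label{sec:conclusion}

Theorem~A is the combination of Theorems~\ref{thm:upper} and~\ref{thm:tree}.

\begin{proof}[Proof of Theorem B]
Let $\Gamma$ have a center $0$ of dimension $n$ and arrows $a\to0$ from leaves
$a=1,\ldots,r$ of dimension one. Put $P_a=p_{a,1}+\bar p_a$. The vectors
\[
 p_{0,k}-P_1,\quad x_{0,k}\quad(1\leq k\leq n),\qquad
 P_a-P_1,\quad\bar x_a\quad(2\leq a\leq r)
\]
form a Darboux basis of a sublattice $\LL'$, so
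$\LL=\LL'\oplus\LL'^\perp$. All directions \eqref{eq:seed} lie in $\LL'$, and
in this basis they are the directions of \cite[Thm.~5.1]{Liu26}. The
description in Lemma~\ref{lem:intrinsic} applies to that seed as well, by
\cite[Prop.~5.3]{Liu26}. If $\cT^\perp$ is the quantum torus of $\LL'^\perp$,
it follows that
\[
 \cA_\Gamma=\cA_{n,r}\otimes\cT^\perp,\qquad
 \cU_\Gamma=\cU_{n,r}\otimes\cT^\perp .
\]
The factor $\cT^\perp$ is free over $\Z[v^{\pm1}]$, and $\delta=\min(n,r)$.
Thus Theorem~\ref{thm:tree} gives the equality in (i). The cluster monomials of
$\cA_{n,r}$ are simple classes of $\cC_{n,r}$ by \cite[Thm.~B]{Liu26}.

If $n=2$ or $r\leq5$, equality over $\Z[v^{\pm1}]$ is \cite[Thm.~A]{Liu26}. In
all other cases Theorem~\ref{thm:obstruction} shows that the element
$w_1+\dots+w_n$ of $\cU_{n,r}$ is not in $\cA_{n,r}$. When $n\leq r-3$, the
same holds for all its nonzero integer multiples. This proves (ii) and (iii).
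\end{proof}

\begin{remark}
The failure also occurs for the commutative algebras. An element of
$\cU_{n,r}$ that vanishes at $v=1$ in one cluster vanishes there in every
cluster, and so is divisible by $v-1$ in $\cU_{n,r}$. Hence $\cU_{n,r}/(v-1)$
embeds in the commutative upper cluster algebra, and the image of $\cA_{n,r}$
is the commutative cluster algebra. Since $\Phi_m$ factors through this
quotient, the two commutative algebras differ over $\Z$ for $n\geq3$ and
$r\geq6$, and over $\C$ for $3\leq n\leq r-3$.
\end{remark}

We do not claim that $\Bbbk_\delta$ is the smallest localization over which
generation holds. For quivers whose underlying graph has a cycle, Theorem~A
identifies the upper algebra and categorifies all mutations, but we have not
determined whether cluster variables generate over $\Q(v)$.

\section*{Declaration of generative AI use}
This article, including its proofs, was produced by a generative AI system.

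\begin{thebibliography}{KKKO18}
\footnotesize

\bibitem[BFN18]{BFN18}
A.~Braverman, M.~Finkelberg, and H.~Nakajima.
Towards a mathematical definition of Coulomb branches of 3-dimensional
$\mathcal N=4$ gauge theories, II.
\emph{Adv. Theor. Math. Phys.} 22(5):1071--1147, 2018.

\bibitem[BFZ05]{BFZ05}
A.~Berenstein, S.~Fomin, and A.~Zelevinsky.
Cluster algebras III: Upper bounds and double Bruhat cells.
\emph{Duke Math. J.} 126(1):1--52, 2005.

\bibitem[BMS18]{BMS18}
E.~Bucher, J.~Machacek, and M.~Shapiro.
Upper cluster algebras and choice of ground ring.
arXiv:1802.04835.

\bibitem[BZ05]{BZ05}
A.~Berenstein and A.~Zelevinsky.
Quantum cluster algebras.
\emph{Adv. Math.} 195(2):405--455, 2005.

\bibitem[CV26]{CV26}
S.~Cautis and E.~Vasserot.
Duality functors for Coulomb branches I.
arXiv:2609.39122.

\bibitem[CW19]{CW19}
S.~Cautis and H.~Williams.
Cluster theory of the coherent Satake category.
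\emph{J. Amer. Math. Soc.} 32(3):709--778, 2019.

\bibitem[CW26]{CW26}
S.~Cautis and H.~Williams.
Canonical bases for Coulomb branches of 4d $\mathcal N=2$ gauge theories.
\emph{Invent. Math.} 245(2):797--869, 2026.

\bibitem[DK25]{DK25}
I.~Dumanski and V.~Krylov.
$K$-theoretic Hikita conjecture for quiver gauge theories.
Preprint, 2025.

\bibitem[JN26]{JN26}
S.~Jindal and A.~Negu\c{t}.
$K$-theoretic Hall algebras and Coulomb branches.
arXiv:2605.19487.

\bibitem[KKKO18]{KKKO18}
S.-J.~Kang, M.~Kashiwara, M.~Kim, and S.-j.~Oh.
Monoidal categorification of cluster algebras.
\emph{J. Amer. Math. Soc.} 31(2):349--426, 2018.

\bibitem[Liu26]{Liu26}
T.~Liu.
Categorified cluster structures on Coulomb branches of certain star-shaped
quivers.
arXiv:2610.11427.

\bibitem[Mil18]{Mil18}
M.~R.~Mills.
On the relationship between green-to-red sequences, local-acyclicity, and upper
cluster algebras.
arXiv:1804.00479.

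\bibitem[MW22]{MW22}
H.-B.~Moon and H.~Wong.
Consequences of the compatibility of skein algebra and cluster algebra on
surfaces.
Preprint, 2022.

\bibitem[Neg23]{Neg23}
A.~Negu\c{t}.
Shuffle algebras for quivers and wheel conditions.
\emph{J. Reine Angew. Math.} 795:139--182, 2023.

\bibitem[SS19]{SS19}
G.~Schrader and A.~Shapiro.
$K$-theoretic Coulomb branches of quiver gauge theories and cluster varieties.
arXiv:1910.03186v2, revised January 2026.

\bibitem[Wee19]{Wee19}
A.~Weekes.
Generators for Coulomb branches of quiver gauge theories.
arXiv:1903.07734.

\end{thebibliography}

\end{document}
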